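\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ch}{char}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\begin{document}

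\title[Surjectivity of all word maps on $\PSL(2,\BC)$]
{Surjectivity of all word maps on $\PSL(2,\BC)$ and their images in $\SL(2,\BC)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an algebraically closed field with $\ch K=0$. We prove that every
nontrivial word is surjective on $\PSL(2,K)$. We also determine the subsets of
$\SL(2,K)$ that are images of nontrivial words. There are exactly five, and two
of them contain no nontrivial unipotent element. In higher rank we describe a
class of words that are surjective on all adjoint semisimple groups over $K$,
and show that the Engel words are surjective on all connected semisimple groups
over $K$.
\end{abstract}
\maketitle

\section{Introduction}

One of the first things to ask about a word map on an algebraic group is whether
it is onto. The survey \cite{GKP3} describes the work on this subject.

Let $F=F_n$ be the free group with generators $g_1,\dots,g_n$, $n\ge2$, and let
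$F^{(1)}\supset F^{(2)}\supset\dots$ be its derived series. A word $w\in F$
defines, for each group $H$, the \emph{word map} $w\colon H^n\to H$. Its image
$w_H$ is a union of conjugacy classes and contains the identity. The word is
\emph{surjective on} $H$ if $w_H=H$.

Throughout the paper $K$ is an algebraically closed field, and algebraic groups
are identified with their groups of $K$-points. Borel's theorem \cite{Bo} states
that if $w\ne1$ and $H$ is connected and semisimple, then $w_H$ is Zariski dense
in $H$. This holds in every characteristic, and it leads to the following
question.

\medskip
\noindent{\bf Question} (\cite[Problem 7]{KKMP}, \cite[Question 2.1(i)]{GKP3}).
Is every nontrivial word that is not a proper power surjective on every
connected complex semisimple group of adjoint type?
\medskip

The Question has been open already for $\PSL(2,\BC)$. This case is also a part
of Mycielski's Problem 16.68 in \cite{Kou}. Let $\ch K=0$. Bandman and Zarhin
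\cite{BZ} proved that the words outside $F^{(2)}$ are surjective on $\PSL(2,K)$.
Another proof was given by Gordeev, Kunyavski\u\i\ and Plotkin, see
\cite{GKP1}, \cite{GKP2}. Inside $F^{(2)}$ only special families have been
treated. Gnutov and Gordeev \cite{GG} constructed recursive sequences of
surjective words that go arbitrarily deep into the derived series. Jezernik and
S\'anchez \cite{JS} settled the nontrivial double commutators
$[[x^k,y^l],[x^m,y^n]]$. More examples are in \cite{BZ} and \cite{Ra}.

Our main result removes all restrictions on the word. For $w\ne1$ let
$\ell_i(w)$ be the number of letters $g_i^{\pm1}$ in a cyclically reduced
conjugate of $w$, and put
$$d(w)=\gcd\bigl(\ell_1(w),\dots,\ell_n(w)\bigr).$$

\begin{theorem}\label{A}
If $\ch K=0$, then every word $w\ne1$ is surjective on $\PSL(2,K)$. The same is
true if $\ch K=p>0$ and $p$ does not divide $d(w)$.
\end{theorem}

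The proof occupies Sections \ref{semisimple} and \ref{unipotent}. Put
$G=\SL(2,K)$, write $I$ for the identity matrix, and let
$$\CU=\{z\in G\mid \tr z=2,\ z\ne I\}$$
be the class of nontrivial unipotent elements. It is known from \cite{BZ} that
the only difficulty is to find a value of $w$ in $\CU\cup-\CU$. We treat the two
signs together: along a polynomial curve the trace of $w$ cannot be totally
ramified over both $2$ and $-2$.

Whether $w_G$ always meets $\CU$ itself is the ``problem of unipotent elements''
of \cite{GKP2}. The answer is negative, so both signs are needed. In Sections
\ref{palindromes} and \ref{images} we construct a counterexample and prove the
following classification.

\begin{theorem}\label{B}
Let $\ch K=0$ and $G=\SL(2,K)$. For every word $w\ne1$ the complement
$G\setminus w_G$ is one of the five sets
$$\emptyset,\qquad -\CU,\qquad \{-I\},\qquad \CU,\qquad \CU\cup\{-I\}.$$
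Each of them occurs for a word in two letters. The last three occur for words
that are not proper powers.
\end{theorem}

In Sections \ref{statements} and \ref{proofs} we turn to groups of arbitrary
rank. There we do not answer the Question in full. We answer it for a class of
words defined by a condition on the exponents (Theorem \ref{C}). This class
contains the Engel words
$$e_1=[x,y]=xyx^{-1}y^{-1},\qquad e_{m+1}=[e_m,y].$$
Gordeev \cite{Go} showed that their images contain all semisimple and all
unipotent elements. To our knowledge, their surjectivity for all $m$ was known
only for some simple groups of rank at most two (see \cite{Go}, \cite{KKMP}).

\begin{corollary}\label{engel}
If $\ch K=0$, then every Engel word is surjective on every connected semisimple
algebraic group over $K$.
\end{corollary}

\section{Polynomial curves and semisimple elements}\label{semisimple}

In this section $G=\SL(2,K)$ and the characteristic is arbitrary. Recall that
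two non-scalar elements of $G$ with the same trace are conjugate in $G$. Put
$$N=\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$

Polynomial families of matrices were used to realize prescribed traces in
\cite{HLS} and \cite{GKP3}. We need such a family for which the degree of the
trace is known.

\begin{lemma}\label{curve}
Let $w\ne1$ and $\ell=\ell_i(w)>0$. There is a matrix $M\in\SL(2,K[t])$ such
that $M(t_0)\in w_G$ for all $t_0\in K$ and $\deg\tr M=\ell$.
\end{lemma}

\begin{proof}
Let $i=1$. Conjugate words have the same image, so we may assume that
$$w=g_1^{\varepsilon_1}v_1\cdots g_1^{\varepsilon_\ell}v_\ell,\qquad
\varepsilon_j=\pm1,\quad v_j\in\langle g_2,\dots,g_n\rangle,$$
where $v_j\neq1$ whenever $\varepsilon_{j+1}=-\varepsilon_j$. The indices are
taken modulo $\ell$. For $a=(a_1,\dots,a_n)\in G^n$ put
$$M(t)=w\bigl(a_1(I+tN),a_2,\dots,a_n\bigr).$$
For $\varepsilon=\pm1$ we have
$$\bigl(a_1(I+tN)\bigr)^{\varepsilon}
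=a_1^{(\varepsilon+1)/2}(I+\varepsilon tN)\,a_1^{(\varepsilon-1)/2}.$$
Therefore
$$\tr M(t)=\tr\prod_{j=1}^{\ell}(I+\varepsilon_jtN)\,h_j(a),\qquad
h_j=g_1^{(\varepsilon_j-1)/2}\,v_j\,g_1^{(\varepsilon_{j+1}+1)/2}.$$
If $\varepsilon_j=\varepsilon_{j+1}$, then $h_j$ is $v_jg_1$ or $g_1^{-1}v_j$.
Otherwise $h_j$ is conjugate to $v_j\ne1$. Thus all the words $h_j$ are
nontrivial.

Let $c_j(a)$ be the lower left entry of $h_j(a)$. Then $Nh_j(a)N=c_j(a)N$ and
$\tr(Nh_j(a))=c_j(a)$. Hence $\tr M$ has degree at most $\ell$, and the
coefficient of $t^\ell$ is $\prod_j\varepsilon_jc_j(a)$. By Borel's theorem each
$c_j$ is a nonzero regular function on $G^n$. Since $G^n$ is irreducible, we can
choose $a$ so that their product does not vanish.
\end{proof}

A nonconstant polynomial takes all values in $K$. So we recover the following
fact, which for $\ch K=0$ is contained in \cite[Section 2]{BZ}.

\begin{corollary}\label{traces}
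If $w\ne1$, then every element of $K$ is the trace of an element of $w_G$. In
particular, $w_G$ contains every $z\in G$ with $\tr z\ne\pm2$. \qed
\end{corollary}

\section{Unipotent elements and surjectivity on $\PSL(2,K)$}\label{unipotent}

The count of roots in the next proof is classical. It is the simplest case of
the Mason--Stothers theorem.

\begin{lemma}\label{key}
Let $\ch K\ne2$, let $M\in\SL(2,K[t])$, and put $f=\tr M$. If the derivative
$f'$ is not the zero polynomial, then $M(t_0)\in\CU\cup-\CU$ for some
$t_0\in K$.
\end{lemma}

\begin{proof}
Write
$M=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$.
Since $\det M=1$,
\begin{equation}\label{disc}
f^2-4=(\alpha-\delta)^2+4\beta\gamma .
\end{equation}
Let $m=\deg f\geq 1$. Let $t_1,\dots,t_s$ be the distinct roots of $f^2-4$, and
let $k_1,\dots,k_s$ be their multiplicities, so that $\sum k_j=2m$.

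Suppose that the assertion is false. Then every $M(t_j)$ is scalar, that is,
$\alpha-\delta$, $\beta$ and $\gamma$ vanish at $t_j$. By \eqref{disc} all
$k_j\ge2$, whence $s\le m$.

The polynomial $\prod_j(t-t_j)^{k_j-1}$ divides $(f^2-4)'=2ff'$. It is prime to
$f$, because $f(t_j)=\pm2\ne0$. So it divides $f'$. But its degree is
$2m-s\ge m$, while $f'$ is nonzero and has degree less than $m$. This is a
contradiction.
\end{proof}

\begin{proposition}\label{either}
Let $w\ne1$. Assume that $\ch K=0$, or that $\ch K$ is an odd prime not dividing
$d(w)$. Then $w_G$ contains $\CU$ or $-\CU$.
\end{proposition}

\begin{proof}
Choose $i$ such that $\ell_i(w)$ is nonzero in $K$, and take $M$ from Lemma
\ref{curve}. The degree of $\tr M$ is nonzero in $K$, so $(\tr M)'\ne0$. By
Lemma \ref{key} the set $w_G$ meets one of the conjugacy classes $\CU$, $-\CU$,
and therefore contains it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
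The image of $w$ on $\PSL(2,K)$ is the projection of $w_G$. It contains the
identity, and by Corollary \ref{traces} it contains all other semisimple
elements. The remaining elements form one class, which is the projection of both
$\CU$ and $-\CU$. If $\ch K\ne2$, this class is in the image by Proposition
\ref{either}.

If $\ch K=2$, then some $\ell_i(w)$ is odd, and so is the exponent sum of $g_i$
in $w$. Substitute the involution $I+N$ for $g_i$ and $I$ for the other
generators. The value of $w$ is $I+N\in\CU$.
\end{proof}

\section{Words in two letters that omit unipotent elements}\label{palindromes}

In this section the characteristic is again arbitrary. A word $a(x,y)$ is a
\emph{palindrome} if it reads the same in both directions. Equivalently,
\begin{equation}\label{pal}
a(x^{-1},y^{-1})=a(x,y)^{-1}.
\end{equation}
The involution in the following lemma is well known in the theory of
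two-generator Kleinian groups. For its connection with palindromes see
\cite{GK}.

\begin{lemma}\label{J}
If $x,y\in G$ have no common eigenvector, then there is $J\in G$ with
$$J^2=-I,\qquad JxJ^{-1}=x^{-1},\qquad JyJ^{-1}=y^{-1}.$$
\end{lemma}

\begin{proof}
Put $J_0=xy-yx$. By the Cayley--Hamilton theorem,
$$J_0x+xJ_0=x^2y-yx^2=(\tr x)J_0 .$$
Since $(\tr x)I-x=x^{-1}$, this gives $J_0x=x^{-1}J_0$. In the same way
$J_0y=y^{-1}J_0$. Hence $\ker J_0$ is invariant under $x$ and $y$, so it is not
a line. It is not $K^2$ either, because commuting matrices have a common
eigenvector. Thus $J_0$ is invertible. The matrix $J=J_0/\sqrt{\det J_0}$ has
determinant $1$ and trace $0$, so $J^2=-I$.
\end{proof}

\begin{proposition}\label{omit}
Let $a,b\in F_2^{(1)}$ be palindromes and let $w=[a,b]$. Then
$w_G\cap\CU=\emptyset$.
\end{proposition}

\begin{proof}
Let $x,y\in G$, and put $A=a(x,y)$, $B=b(x,y)$.

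{\bf Case 1.} The matrices $x,y$ have a common eigenvector. We may assume that
they are upper triangular. Since $a,b\in F_2^{(1)}$, the matrices $A,B$ are
upper triangular and unipotent. They commute, so $w(x,y)=I$.

{\bf Case 2.} There is no common eigenvector. Take $J$ from Lemma \ref{J}. By
\eqref{pal} we have $JAJ^{-1}=A^{-1}$ and $JBJ^{-1}=B^{-1}$. Put $z=ABJ\in G$.
As $J^{-1}=-J$, we get
$$w(x,y)=AB\cdot JABJ^{-1}=-z^2=I-(\tr z)\,z .$$
Hence $\tr w(x,y)=2-(\tr z)^2$. If this trace equals $2$, then $\tr z=0$ and
$w(x,y)=I$.
\end{proof}

\begin{example}\label{ex}
The word
\begin{equation}\label{c}
c(x,y)=xyx^{-1}y^{-2}x^{-1}yx
\end{equation}
is a palindrome, and both of its exponent sums are zero. By Proposition
\ref{omit} the word
$$w_1=[c(x,y),c(y,x)]$$
takes no value in $\CU$. Let us show that for $\ch K=0$ it takes the value $-I$.
This will also prove that $w_1\ne1$ in $F_2$.

Choose $\qi,\qj\in G$ with $\qi^2=\qj^2=-I$ and $\qi\qj=-\qj\qi$. Put
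$\qk=\qi\qj$ and
$$x=\frac{I+\qi}{\sqrt2},\qquad y=\frac{I+\qj}{\sqrt2},\qquad
z=\frac{I+\qk}{\sqrt2}.$$
These matrices lie in $G$, and their squares are $\qi,\qj,\qk$. From
$\qj x^{-1}=x\qj$ we get $x\qj x^{-1}=\qk$ and $x^{-1}\qj x=-\qk$. So
$xyx^{-1}=z$ and $x^{-1}yx=z^{-1}$. Consequently
$$c(x,y)=z(-\qj)z^{-1}=-z^2\qj=-\qk\qj=\qi .$$
Interchanging $\qi$ and $\qj$ gives $c(y,x)=\qj$. Thus
$w_1(x,y)=[\qi,\qj]=-I$.
\end{example}

By a theorem of Sch\"utzenberger \cite{Sch}, a nontrivial commutator in a free
group is not a proper power. In characteristic $2$ we have $\PSL(2,K)=G$, so the
word $w_1$ gives the following.

\begin{corollary}\label{two}
If $\ch K=2$, there is a nontrivial word that is not a proper power and is not
surjective on $\PSL(2,K)$. \qed
\end{corollary}

\begin{remark}
Some condition on $p$ is necessary in Theorem \ref{A}, since in characteristic
$p$ a nontrivial unipotent element of $\PSL(2,K)$ is not a $p$-th power. For odd
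$p$ we do not know whether the $p$-th powers are the only words that fail to be
surjective. For $p=2$ they are not, by Corollary \ref{two}.
\end{remark}

\section{Images of word maps on $\SL(2,K)$}\label{images}

From now on $\ch K=0$. We shall use the following observation: for $A,B\in G$,
\begin{equation}\label{anti}
[A,B]=-I\quad\text{implies}\quad A^2=-I .
\end{equation}
Indeed, in this case $BAB^{-1}=-A$, so $\tr A=0$.

\begin{proof}[Proof of Theorem \ref{B}]
By Corollary \ref{traces}, the set $G\setminus w_G$ is a union of some of the
classes $\{-I\}$, $\CU$, $-\CU$, and it does not contain both $\{-I\}$ and
$-\CU$. By Proposition \ref{either} it does not contain both $\CU$ and $-\CU$.
This leaves the five sets in the statement. We now realize each of them.

{\bf Case 1.} The word $x$ is surjective.

{\bf Case 2.} If $\tr(x^2)=-2$, then $\tr x=0$ and $x^2=-I$. So the word $x^2$
omits $-\CU$, and by the list it omits nothing else.

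{\bf Case 3.} Let $w_0=[x,[x^2,y]]$. If $w_0(x,y)=-I$, then $x^2=-I$ by
\eqref{anti}. But then $[x^2,y]=I$ and $w_0(x,y)=I$. So $w_0$ omits $-I$. For
$x=\operatorname{diag}(2,1/2)$ and $y=I+N$ we have $[x^2,y]=I+15N$ and
$w_0(x,y)=I+45N\in\CU$. Hence $w_0\ne1$, and the complement of its image is
$\{-I\}$.

{\bf Case 4.} The word $w_1$ of Example \ref{ex} omits $\CU$ and takes the value
$-I$. The complement of its image is $\CU$.

{\bf Case 5.} With $c$ as in \eqref{c}, put
$$b=xc^2x^{-2}c^2x,\qquad w_2=[c,b].$$
Write $c=xrx$, where $r=yx^{-1}y^{-2}x^{-1}y$. Then $b=x^2rx^2r^2x^2rx^2$, and
there is no cancellation in the products $cb$ and $bc$. The first begins with
$xy$ and the second with $x^2$. So $w_2\ne1$.

The word $b$ is a palindrome and lies in $F_2^{(1)}$. Hence $w_2$ omits $\CU$ by
Proposition \ref{omit}. If $w_2(x,y)=-I$, then $c(x,y)^2=-I$ by \eqref{anti}.
But then $b(x,y)=I$ and $w_2(x,y)=I$. So the complement of the image of $w_2$ is
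$\CU\cup\{-I\}$.

Finally, $w_0,w_1,w_2$ are nontrivial commutators, so they are not proper powers
\cite{Sch}.
\end{proof}

\section{Groups of higher rank: Statements}\label{statements}

We begin with a consequence of Theorem \ref{A} that holds for all words. Let $H$
be a connected semisimple group over $K$ and let $u\in H$ be unipotent. By the
Jacobson--Morozov theorem there is a homomorphism of algebraic groups
$\varphi\colon\SL(2,K)\to H$ with $\varphi(I+N)=u$. The element $u$ is called
\emph{even} if all weights of the diagonal torus of $\SL(2,K)$ on $\Lie(H)$ are
even. Regular unipotent elements are even, and more generally so are the
distinguished ones \cite[Chapter 5]{Ca}.

\begin{corollary}\label{even}
If $H$ is of adjoint type and $w\ne1$, then $w_H$ contains all even unipotent
elements of $H$.
\end{corollary}

To reach all elements of $H$ we impose a condition on the word. For $j\in\BZ$
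put $x_j=y^jxy^{-j}$. A word in $x,y$ in which $y$ has exponent sum zero can be
written as
\begin{equation}\label{levels}
w=x_{B_1}^{a_1}x_{B_2}^{a_2}\cdots x_{B_k}^{a_k},\qquad a_i\ne0 .
\end{equation}
Let $I_+$ and $I_-$ be the sets of indices $i$ for which $B_i$ is maximal and
minimal, respectively.

\begin{definition}\label{sep}
A word is \emph{separated} if it is conjugate to a product \eqref{levels} in
which every element of $I_+$ is smaller than every element of $I_-$, and both
sums
$$A_+=\sum_{i\in I_+}a_i,\qquad A_-=\sum_{i\in I_-}a_i$$
are nonzero.
\end{definition}

If $k\ge2$ and the maximum and the minimum of the $B_i$ are each attained once,
then \eqref{levels} is separated, as one sees by permuting the factors
cyclically. This special condition is familiar from Brown's criterion for
one-relator groups \cite{Br}.

By a \emph{simple} algebraic group we mean a connected semisimple group with
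irreducible root system. Its centre may be nontrivial.

\begin{theorem}\label{C}
Let $\ch K=0$ and let $w$ be a separated word. For every simple algebraic group
$H$ over $K$ the image $w_H$ contains all non-central elements. In particular,
$w$ is surjective on every connected semisimple group of adjoint type over $K$.
\end{theorem}

\begin{remark}
Central elements have to be excluded. The word
$w_0(y,x)=x_3x_1^{-1}x_0x_2^{-1}$ is separated, and by Section \ref{images} it
omits $-I$ on $\SL(2,K)$.
\end{remark}

For words in $n$ letters we obtain the following criterion.

\begin{corollary}\label{many}
Let $w=l_1\cdots l_s\in F$ be cyclically reduced, where $s\ge2$ and each $l_j$
is a generator or the inverse of one. Suppose that there is a homomorphism
$\phi\colon F\to\BZ$ with $\phi(w)=0$ such that the sequence
$\phi(l_1\cdots l_j)$, $1\le j\le s$, attains its maximum once and its minimum
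once. Then the conclusions of Theorem \ref{C} hold for $w$.
\end{corollary}

To prove Theorem \ref{C} we degenerate the word map to the product of two
opposite unipotent subgroups. Let $H$ be simple and simply connected, with a
maximal torus $T$. Let $U^+$ and $U^-$ be the unipotent radicals of two opposite
Borel subgroups containing $T$. Then
$$Y=U^-U^+\cong U^-\times U^+$$
is a smooth subvariety of $H$ of codimension $r=\dim T$. We use the Gauss
decomposition with prescribed semisimple part, which is due to Ellers and
Gordeev.

\begin{theorem}[see \cite{CEG}]\label{gauss}
For every $h\in T$, every non-central conjugacy class of $H$ meets $U^-hU^+$.
\end{theorem}

In particular, every non-central class meets $Y$. We need an intersection point
that survives a deformation of $Y$.

\begin{lemma}\label{trans}
Let $C$ be a non-central conjugacy class of $H$. There is a point $z\in C\cap Y$
at which the tangent spaces satisfy $T_zC+T_zY=T_zH$.
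\end{lemma}

\section{Groups of higher rank: Proofs}\label{proofs}

\begin{proof}[Proof of Corollary \ref{even}]
If $u$ is even, then $\varphi(-I)$ acts trivially on $\Lie(H)$. As $H$ is
adjoint, $\varphi(-I)=1$. So $\varphi$ factors through $\PSL(2,K)$, and by
Theorem \ref{A} its whole image lies in $w_H$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trans}]
Let $\fh,\ft,\fn^\pm$ be the Lie algebras of $H,T,U^\pm$. By Theorem \ref{gauss}
the variety $X=C\cap Y$ is not empty. Since $H$ is smooth,
\begin{equation}\label{lower}
\dim X\ge\dim C-r .
\end{equation}
The torus $T$ acts on $C$, $Y$ and $X$ by conjugation. For $z\in X$ let $S_z$ be
the identity component of its stabilizer in $T$. Write $z=vu$ with $v\in U^-$,
$u\in U^+$. This expression is unique, so an element of $T$ commutes with $z$ if
and only if it commutes with $v$ and $u$. As $\ch K=0$, it follows that
$$\Lie(S_z)=\{\xi\in\ft\mid \Ad(v)\xi=\Ad(u)\xi=\xi\}.$$

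{\bf Step 1.} \emph{The codimension of $T_zC+T_zY$ in $T_zH$ is $\dim S_z$.}

Identify $\fh$ with $T_zH$ by $\xi\mapsto v\xi u$. This identification is
$S_z$-equivariant, and under it
$$T_zY=\fn^-\oplus\fn^+,\qquad
T_zC=\{\Ad(v^{-1})\eta-\Ad(u)\eta\mid\eta\in\fh\}.$$
With respect to the Killing form, the orthogonal complement of the sum of these
spaces consists of those $\xi\in\ft$ for which
$$\Ad(v)\xi=\Ad(u^{-1})\xi .$$
The left side lies in $\xi+\fn^-$ and the right side lies in $\xi+\fn^+$. So the
equality holds exactly when both sides equal $\xi$. Thus the orthogonal
complement is $\Lie(S_z)$.

{\bf Step 2.} \emph{Let $S=S_z$ and $q=\dim S$. The weight spaces of $S$ in
$T_zC$ with nonzero weight have total dimension at least $2q$.}

As an $S$-module, $T_zC$ is $\fh/\fh^z$, where $\fh^z$ is the space of vectors
fixed by $\Ad(z)$. The operator $\Ad(z)$ preserves each weight space $\fh_\chi$
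of $S$. So $\chi$ is a weight of $T_zC$ if and only if $\Ad(z)$ is not the
identity on $\fh_\chi$. The Killing form gives a perfect $\Ad(z)$-invariant
pairing of $\fh_\chi$ with $\fh_{-\chi}$. Hence the set $\Sigma$ of nonzero
weights of $T_zC$ satisfies $\Sigma=-\Sigma$. It is therefore enough to show
that $\Sigma$ generates a group of rank $q$.

If it does not, then a subtorus $S'\subset S$ of positive dimension acts
trivially on $T_zC$. The fixed locus of a torus acting on a smooth variety is
smooth, and its tangent space at a point is the space of fixed tangent vectors
\cite{Iv}. Since $C$ is irreducible, $S'$ then acts trivially on $C$. So the
centralizer of the set $C$ is a closed normal subgroup of $H$ of positive
dimension, and it must be $H$. This is impossible, because $C$ is not central.

{\bf Step 3.} \emph{There is a point $z\in X$ with $S_z=1$.}

Let $z\in X$, $S=S_z$ and $q=\dim S$. By Step 1 the space $E=T_zC\cap T_zY$ has
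dimension $\dim C-r+q$. The torus $S$ acts trivially on $T_zH/T_zY\cong\ft$.
Hence $E$ contains all weight spaces of $T_zC$ with nonzero weight. By Step 2
the space $E^S$ of fixed vectors satisfies
$$\dim E^S\le\dim C-r-q .$$
The tangent space at $z$ to the fixed locus $X^S$ is contained in $E^S$.
Therefore, for each subtorus $S\subset T$, the constructible set
$\{z\in X\mid S_z=S\}$ has dimension at most $\dim C-r-\dim S$.

A torus acting on the affine variety $H$ has only finitely many different
stabilizers. So the points $z\in X$ with $S_z\ne1$ form a set of dimension less
than $\dim C-r$. By \eqref{lower} this set is not all of $X$.

By Step 1, a point with $S_z=1$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
A non-central element of $H$ lifts to a non-central element of the simply
connected cover. So we may assume that $H$ is simply connected. We may also
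assume that $w$ is equal to a product \eqref{levels} as in Definition \ref{sep}.
Put $m=\min B_i$ and $M=\max B_i$. The sets $I_+$ and $I_-$ are disjoint, so
$m<M$.

Choose a cocharacter $\tau\colon K^*\to T$ that pairs positively with all
positive roots. The maps
\begin{equation}\label{contract}
(t,u)\mapsto\tau(t)u\tau(t)^{-1},\qquad (t,v)\mapsto\tau(t)^{-1}v\tau(t)
\end{equation}
extend to morphisms $\BA^1\times U^+\to U^+$ and $\BA^1\times U^-\to U^-$, which
take the value $1$ for $t=0$.

For $t\ne0$, $u\in U^+$ and $v\in U^-$ let $W(t,u,v)=w(x,y)$, where
$$y=\tau(t),\qquad x=(y^{-m}uy^{m})(y^{-M}vy^{M}).$$
Then
$$x_j=(y^{j-m}uy^{m-j})(y^{j-M}vy^{M-j}).$$
By \eqref{contract}, for $m\le j\le M$ this expression extends to a morphism on
$\BA^1\times U^+\times U^-$. Its value at $t=0$ is $u$ for $j=m$, is $v$ for
$j=M$, and is $1$ for $m<j<M$. Hence $W$ extends to a morphism
$\BA^1\times U^+\times U^-\to H$. Since $I_+$ precedes $I_-$,
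$$W(0,u,v)=v^{A_+}u^{A_-}.$$
In characteristic zero a nonzero power map on a unipotent group is an
isomorphism of varieties: in exponential coordinates it is multiplication by a
nonzero scalar. So $W(0,\cdot,\cdot)$ is an isomorphism of $U^+\times U^-$ onto
$Y$.

Let $C$ be a non-central conjugacy class. Take $z\in C\cap Y$ from Lemma
\ref{trans} and write $z=W(0,u_0,v_0)$. Consider the morphism of smooth
varieties
\begin{gather*}
\Psi\colon\BA^1\times H\times U^+\times U^-\to\BA^1\times H,\\
\Psi(t,h,u,v)=\bigl(t,\ hW(t,u,v)h^{-1}\bigr).
\end{gather*}
The image of its differential at $(0,1,u_0,v_0)$ contains
$0\oplus(T_zC+T_zY)=0\oplus T_zH$, and it projects onto the tangent line to
$\BA^1$. So this differential is surjective, and $\Psi$ is smooth near that
point. Smooth morphisms are open. Hence the image of $\Psi$ contains a Zariski
neighbourhood of $(0,z)$, and in particular a point $(t,z)$ with $t\ne0$.

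For $t\ne0$ every element $hW(t,u,v)h^{-1}$ is a value of $w$. Thus $z\in w_H$
and $C\subset w_H$. The last assertion of the theorem follows because an adjoint
group is a direct product of simple groups with trivial centre.
\end{proof}

\begin{proof}[Proof of Corollary \ref{many}]
Replacing some generators by their inverses, we may assume that all
$\phi(g_i)\ge0$. View $w$ as a closed path whose edges are the letters $l_j$ and
whose vertices have heights $\phi(l_1\cdots l_j)$. The two letters at the
highest vertex are $g_\alpha g_\beta^{-1}$ with $\alpha\ne\beta$. The two
letters at the lowest vertex are $g_\gamma^{-1}g_\delta$ with $\gamma\ne\delta$.
Here $\phi(g_\alpha)>0$ and $\phi(g_\delta)>0$.

Substitute $y^{\phi(g_i)}$ for $g_i$, with an extra factor $x$ on the right if
$i=\alpha$ and an extra factor $x$ on the left if $i=\delta$. We obtain a
product $w'$ of the form \eqref{levels}. Its numbers $B_i$ are the heights of
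the upper ends of the edges $g_\alpha^{\pm1}$ and of the lower ends of the edges
$g_\delta^{\pm1}$. Among these the highest vertex occurs once, and so does the
lowest. Hence $w'$ is separated, and $w_H\supset w'_H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{engel}]
We have $e_1=x_0x_1^{-1}$ and $e_{m+1}=e_m\cdot ye_m^{-1}y^{-1}$, and
conjugation by $y$ sends $x_j$ to $x_{j+1}$. By induction, $e_m$ is a product of
factors $x_j^{\pm1}$ with $0\le j\le m$, in which $j=0$ and $j=m$ occur once
each. So $e_m$ is separated.

A connected semisimple group is a quotient of a direct product of simple groups,
so we may assume that $H$ is simple. By Theorem \ref{C} only the central
elements remain, and they lie in a maximal torus $T$. For these we use Got\^o's
argument \cite{Gt}, as in \cite{Go}. Let $y\in N_H(T)$ represent a Coxeter
element. A Coxeter element fixes no nonzero vector of $\Lie(T)$, so the
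homomorphism $T\to T$, $x\mapsto[x,y]$, is surjective. Its $m$-th iterate is
$x\mapsto e_m(x,y)$. Hence $T$ lies in the image of $e_m$.
\end{proof}

\end{document}
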